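\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\eps{\varepsilon}
\def\dist{{\rm dist}}

\begin{document}

\title{On the Gromov Width and the Difference Body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\em {\bf Abstract:} We study how far apart two normalized
symplectic capacities of a convex body in $\R^{2n}$ can be. It is an
open question whether their ratio is bounded independently of the
dimension. For general convex bodies the estimate in the literature is
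$4n^2$, due to Viterbo. We reduce it to $\sqrt n$, up to a power of
$\log n$. This follows from an embedding theorem: up to a power of
$\log n$, the Gromov width of a convex body is at least the linear
Gromov width of its difference body. In particular, every convex body
of minimal width $1$ contains a symplectic ball of radius of order
$\log^{-8}n$, although the largest Euclidean ball in it may have radius
of order $n^{-1/2}$. For simplices, and for all bodies whose difference
body has bounded cotype-$2$ constant, we answer the question up to a
power of $\log n$.}

\section{Introduction and Main results}

This paper deals with a symplectic embedding problem in high dimension,
using tools which come mostly from convexity and probability. We wish
to place a large symplectic ball inside a convex body which has no
symmetry, and which may be very thin near each of its points. The
embeddings we construct are highly non-linear, but they are composed of
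elementary Hamiltonian flows.

We work in $\R^{2n}=\CC^n$ with the Euclidean inner product
$\langle\cdot,\cdot\rangle$, the complex structure $J$ and the
symplectic form $\omega(u,v)=\langle Ju,v\rangle$. A convex body is a
compact convex set with non-empty interior. The following notion is due
to Ekeland and Hofer~\cite{EH}.

\begin{definition}
A normalized symplectic capacity is a function $c$ from subsets of
$\R^{2n}$ to $[0,\infty]$ such that:
\begin{enumerate}
\item[(P1)] $c$ is monotone with respect to inclusion,
\item[(P2)] $c$ is invariant under symplectomorphisms of $\R^{2n}$, and
$c(\lambda S)=\lambda^2c(S)$ for $\lambda>0$,
\item[(P3)] $c$ equals $\pi r^2$ on the ball $B^{2n}(r)$ and on the
cylinder $B^2(r)\times\CC^{n-1}$.
\end{enumerate}
\end{definition}

Two examples arise from Gromov's non-squeezing theorem~\cite{G}. The
{\it Gromov width} $c_B(K)$ is the supremum of $\pi r^2$ over the balls
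$B^{2n}(r)$ which embed symplectically into $K$. The {\it cylindrical
capacity} $c^Z(K)$ is the infimum of $\pi r^2$ over the cylinders
$B^2(r)\times\CC^{n-1}$ into which $K$ embeds symplectically. By the
extension after restriction principle (see~\cite{EH},~\cite{Sch}), every
normalized capacity of a convex body lies between these two.

For a long time $c_B$ and $c^Z$ were expected to coincide on convex
bodies. This was disproved by Haim-Kislev and Ostrover~\cite{HKO}. Their
example does not affect the following weaker statement, which appears
as Problem~1.4 in~\cite{H}, Problem~8 in~\cite{CHLS} and Question~1.3
in~\cite{GO} (see also~\cite{O}).

\begin{question}\label{question}
Is there a universal constant $A$ such that $c^Z(K)\le A\,c_B(K)$ for
all $n$ and all convex bodies $K\subset\R^{2n}$?
\end{question}

A comparison with John's ellipsoid gives the following
bound~\cite{V}.

\begin{theorem}[Viterbo]
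Every convex body $K\subset\R^{2n}$ satisfies $c^Z(K)\le 4n^2c_B(K)$.
\end{theorem}

To our knowledge no bound of smaller order for general bodies has been
published. More is known under symmetry assumptions. Gluskin and
Ostrover~\cite{GO} showed that on centrally symmetric bodies $c^Z$ is
at most four times the Ekeland--Hofer--Zehnder capacity (see
also~\cite{AK}). The Gromov width of the Lagrangian product of a
symmetric body and its polar was recently shown to be $4$
in~\cite{OA}, and Tang and Zhang~\cite{TZ} deduced that $c_B=c^Z$ on all
symmetric Lagrangian products. Our result assumes neither symmetry nor
a product structure.

\begin{theorem}\label{thm-ratio}
There is a universal constant $A$ such that for all $n$ and all convex
bodies $K\subset\R^{2n}$,
\[ c^Z(K)\le A\sqrt n\,\log^{16}(2n)\,c_B(K). \]
\end{theorem}

This falls short of answering Question~\ref{question} for general
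bodies. For several classes of bodies, including all simplices, we
remove the factor $\sqrt n$, and so answer the question up to the
logarithmic term (see Section~\ref{sec-special}). We have not tried to
optimize the exponent $16$.

Both statements come from a stronger one, which involves the
difference body $K-K=\{x-y:x,y\in K\}$. Let $c_B^{lin}$ be defined as
$c_B$ is, but using affine symplectic maps only.

\begin{theorem}\label{thm-main}
There is a universal constant $A$ such that for all $n$ and all convex
bodies $K\subset\R^{2n}$,
\[ c_B^{lin}(K-K)\le A\log^{16}(2n)\,c_B(K). \]
\end{theorem}

Recall that the minimal width of $K$, that is, the least distance
between two parallel supporting hyperplanes, is the inradius of $K-K$.
Steinhagen's theorem~\cite{St} implies that a convex body of minimal
width $1$ in $\R^N$ contains a Euclidean ball of radius
$1/(2\sqrt{N+1})$, and the regular simplex shows that this order is
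correct. For symplectic balls the power of the dimension disappears.

\begin{corollary}\label{cor-width}
A convex body $K\subset\R^{2n}$ of minimal width $w$ satisfies
\[ c_B(K)\ge\frac{w^2}{A\log^{16}(2n)}. \]
\end{corollary}

The Euclidean ball shows that Theorem~\ref{thm-main} and
Corollary~\ref{cor-width} are sharp up to the logarithmic term.

\noindent{\bf The method:} Suppose that $K-K$ contains the unit ball.
Two kinds of sets can then be translated into a moderate dilate of $K$:
a fixed symmetric body $C$ of large Gaussian measure, and any finite
list of vectors whose squared lengths sum to at most $1$. We deform a
ball so that its position is determined, up to $C$ and a few such
lists, by the action variables of a small group of coordinates. A
translation which depends only on action variables can be realized
symplectically. The coordinates which held the information are treated
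in the same way by a smaller group, and so on.

\noindent{\bf Related techniques:} The embeddings of discs into
rectangles which we use go back to Traynor~\cite{T} and
Schlenk~\cite{Sch}. Separating the parts of a domain by moving them in
other coordinates is familiar from symplectic
folding~\cite{LM},~\cite{Sch} and from Guth's work~\cite{Gu}. The
Hamiltonian which records the position is a classical form of von
Neumann's measurement coupling. The code it records combines the
locality-sensitive hash functions of~\cite{DIIM} with the idea of
superimposed codes~\cite{KS}. Williamson's normal form of an ellipsoid
attached to the body, together with Markov's inequality for a random
complex subspace, was used by Artstein-Avidan and Ostrover~\cite{AO} to
bound capacities from above.

\noindent{\bf Notations:} The letter $A$ stands for a universal
constant whose value may change from line to line, while $A_1,A_2$ and
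$\Lambda_0$ are fixed. Logarithms are natural. We write $B$ for the
closed Euclidean unit ball, $h_K$ for the support function of $K$, and
$\|\cdot\|_C$ for the norm with unit ball $C$. For a subspace $U$, we
denote by $P_U$ the orthogonal projection, by $B_U$ the ball $B\cap U$,
and by $\Gamma_U$ a standard Gaussian vector in $U$. The {\it actions}
of $w\in\CC^D$ are $I(w)=(\pi|w_1|^2,\ldots,\pi|w_D|^2)$.

When $1/\delta$ is an integer, the hyperplanes
$I_a\in\delta{\mathbb Z}$ and $I_a-I_b\in\delta{\mathbb Z}$ cut the cube
$[0,1]^D$ into $D!\,\delta^{-D}$ simplices. We call this triangulation
$\Sigma(D,\delta)$. Each of its simplices has an edge of length $\delta$
parallel to each axis, and coordinate projections send simplices into
simplices. The barycentric coordinate of a vertex $v$ is denoted by
$\lambda_v$. Thus $\sum_v\lambda_v=1$, and $\lambda_v(I)>0$ implies
$\|I-v\|_\infty\le\delta$.

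\noindent{\bf Structure of the paper:} Section~\ref{sec-examples}
contains two examples which explain the difficulty and our way around
it. Section~\ref{sec-estimates} collects the estimates from convexity
and probability, and derives Theorem~\ref{thm-ratio} from
Theorem~\ref{thm-main}. The embedding is constructed in
Section~\ref{sec-proof}, and special classes of bodies are treated in
Section~\ref{sec-special}.

\section{Two Model Examples}\label{sec-examples}

\subsection{The Regular Simplex}

Let $\Delta\subset\R^{2n}$ be a regular simplex of minimal width $1$,
rotated in an arbitrary way. Its inscribed ball has radius
$\sqrt{2n+2}/(4n+2)$, and is the ellipsoid of maximal volume in
$\Delta$. Since symplectic maps preserve volume,
\[ c_B^{lin}(\Delta)\le\frac{\pi}{4n},\qquad{\rm whereas}\qquad
c_B^{lin}(\Delta-\Delta)\ge\pi. \]
Hence affine maps miss the bound of Theorem~\ref{thm-main} by a factor
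of almost $n$.

\subsection{The Positive Part of the Ball}

Let $K=B\cap\R_+^{2n}$. Then $B\subset K-K$, while the inradius of $K$
is of order $n^{-1/2}$. So no single translation moves $B$ into a bounded
dilate of $K$. However, once the actions $I$ of a point $z\in B$ are
known, we may choose
\[ m(I)=(1+i)\bigl(\sqrt{I_1/\pi},\ldots,\sqrt{I_n/\pi}\bigr), \]
and then $z+m(I)\in 3K$. The map $z\mapsto z+m(I(z))$ is not symplectic.
The following observation shows that the difficulty disappears when the
actions belong to coordinates other than the translated ones.

\begin{lemma}\label{lem-control}
Let $W=\CC^D$ be a complex subspace of $\CC^n$ with unitary coordinates,
and let $\xi:\R^D\to W^\perp$ be smooth. There is a symplectomorphism of
$W^\perp\oplus W$ of the form
\[ (x,w)\mapsto\bigl(x+\xi(I(w)),\,w'\bigr),\qquad I(w')=I(w). \]
\end{lemma}

\begin{proof}
The Hamiltonian $\pm\omega(\xi(I(w)),x)$ Poisson commutes with the
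actions of $w$. With the appropriate sign, its flow moves $x$ with the
constant velocity $\xi(I(w))$. Take the time-one map.
\end{proof}

No bound on $\xi$ or on its derivatives is needed here, since they
affect only the arguments of the coordinates of $w$.

\section{Preliminary estimates}\label{sec-estimates}

We begin with the linear part of the argument. Write
$E(a_1,\ldots,a_n)=\{z:\sum|z_j|^2/a_j^2\le1\}$, where
$a_1\le\ldots\le a_n$. By Williamson's theorem (see~\cite{McS}), every
centered ellipsoid is a linear symplectic image of such a set, and all
its normalized capacities equal $\pi a_1^2$.

For a symmetric convex body $X$, regard $J$ as an operator from the
space with unit ball $X^\circ$ to the space with unit ball $X$. Let
$\|J\|_X$ be its norm. Let $\gamma_X$ be its Hilbertian factorization
norm, that is, the minimum of $\|S_1\|\,\|S_2\|$ over all factorizations
$J=S_1S_2$ through $\ell_2^{2n}$.

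\begin{lemma}\label{lem-linear}
Let $K\subset\R^{2n}$ be a convex body and $X=K-K$. Then
\[ c^Z(K)\le\frac8\pi\,\frac{\gamma_X}{\|J\|_X}\,c_B^{lin}(X). \]
\end{lemma}

\begin{proof}
A translate of $K$ lies in $X$, and $c^Z(X)\le4/\|J\|_X$ by Theorem~1.6
of~\cite{GO}. It remains to show that
$c_B^{lin}(X)\ge\pi/(2\gamma_X)$. Write $J=\alpha\beta^t$, where
$\alpha B$ and $\beta B$ lie in $\sqrt{\gamma_X}\,X$. The ellipsoid
$\mathcal E$ with
\[ h_{\mathcal E}(u)^2=\frac{|\alpha^tu|^2+|\beta^tu|^2}{2\gamma_X} \]
lies in $X$, and
$\omega(u,v)\le2\gamma_Xh_{\mathcal E}(u)h_{\mathcal E}(v)$ for all
$u,v$. Write $\mathcal E=SE(a_1,\ldots,a_n)$ with $S$ symplectic, and
choose $u,v$ with $S^tu=e_1$ and $S^tv=Je_1$. This gives
$1\le2\gamma_Xa_1^2$.
\end{proof}

John's theorem gives $\gamma_X\le\sqrt{2n}\,\|J\|_X$. Therefore
Theorem~\ref{thm-ratio} follows from Theorem~\ref{thm-main} and
Lemma~\ref{lem-linear}.

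In the rest of this section we assume that $n$ is large and that
\begin{equation}\label{eq-width}
0\in K,\qquad B\subset K-K.
\end{equation}
We look for sets which can be translated into $K$.

\begin{lemma}\label{lem-list}
If $\sum_{i=1}^L|y_i|^2\le1$, then there is $m\in2K$ such that
$m\pm y_i\in2K$ for all $i$.
\end{lemma}

\begin{proof}
For independent random signs $\epsilon_i$ let $y=\sum\epsilon_iy_i$, so
that $\E|y|\le1$. By~(\ref{eq-width}) we may write $y=x-x'$ with
$x,x'\in|y|K$. Put $m=\E(x+x')$. Since $y_i=\E\epsilon_iy$,
\[ m\pm y_i=\E\bigl[(1\pm\epsilon_i)x+(1\mp\epsilon_i)x'\bigr]
\in2(\E|y|)K\subset2K. \qedhere \]
\end{proof}

The next proposition provides the body $C$ from the introduction.
Related estimates for non-symmetric bodies were obtained by
Rudelson~\cite{R}, and in the isotropic position by Bizeul and
Klartag~\cite{BK}.

\begin{proposition}\label{prop-core}
There are a symmetric convex body $C$ and a point $m_C$ such that
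$m_C+C\subset K$ and
\[ \E\|\Gamma_{\CC^n}\|_C\le A\sqrt n\,\log n. \]
\end{proposition}

\begin{proof}
Put $N=2n$. For $x\in4K$ let $C_x=\{y:x\pm y\in4K\}$, a symmetric
compact convex set. We claim that for every probability measure $\nu$
on $sB$, $0<s\le1$, there is $x\in4K$ with
\begin{equation}\label{eq-pigeon}
\nu(C_x)\ge e^{-2Ns^2}.
\end{equation}
Indeed, let $L=\lfloor s^{-2}\rfloor$ and $y_1,\ldots,y_L\in sB$. If $m$
is given by Lemma~\ref{lem-list}, then all the $y_i$ lie in $C_x$
whenever $x\in m+2K$. This set occupies the fraction $2^{-N}$ of $4K$.
Choose the $y_i$ independently according to $\nu$. By Fubini's theorem,
the average of $\nu(C_x)^L$ over $x\in4K$ is at least $2^{-N}$. As
$L\ge s^{-2}/2$, the claim follows.

Let $g=\Gamma_{\CC^n}/(8\sqrt N)$. The Gaussian concentration inequality
(see~\cite{L}) states that for every closed set $Q$,
\begin{equation}\label{eq-conc}
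\PP(g\in Q)\,\PP(\dist(g,Q)\ge t)\le e^{-16Nt^2}.
\end{equation}
We construct symmetric compact convex sets $Q_j$, each contained in a
translate of $4jK$, such that $\PP(\dist(g,Q_j)\le2^{-j})\ge1/2$. Start
with $Q_0=\{0\}$. Given $Q_j$, put $s=2^{-j}$ and suppose that
$Ns^2\ge1$. Let $\nu$ be the law of the difference between $g$ and its
nearest point in $Q_j$, conditioned on $\dist(g,Q_j)\le s$. Take $x$ as
in~(\ref{eq-pigeon}) and set $Q_{j+1}=Q_j+C_x$. Then
$\PP(g\in Q_{j+1})\ge\frac12e^{-2Ns^2}$, and by~(\ref{eq-conc}),
\[ \PP\bigl(\dist(g,Q_{j+1})\ge s/2\bigr)\le2e^{-2Ns^2}\le1/2. \]

Stop at the first $j$ with $2^{-j}<N^{-1/2}$, and let
$Q=Q_j+N^{-1/2}B$. By Steinhagen's theorem, $Q$ lies in a translate of
$(4j+3)K$. Also $\PP(g\in Q)\ge1/2$. The mean of a norm of a Gaussian
vector is at most a constant times its median, so $\E\|g\|_Q\le A$. The
body $C=Q/(4j+3)$ is as required.
\end{proof}

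We fix this body $C$, and for a subspace $U$ we put
$\mu(U)=\E\|\Gamma_U\|_C$. By Jensen's inequality $\mu$ is monotone under
inclusion. Comparing $U$ with a line in it, we get
\begin{equation}\label{eq-inradius}
B_U\subset2\mu(U)\,C.
\end{equation}

\begin{lemma}\label{lem-blocks}
Let $V'$ be a complex subspace of dimension $\lfloor n/2\rfloor$, and let
$k_1,\ldots,k_T$ be positive integers with sum at most $\dim_\CC V'$,
where $T\le\log n$. There are mutually orthogonal complex subspaces
$U_i\subset V'$ with $\dim_\CC U_i=k_i$ and
$\mu(U_i)\le A\sqrt{k_i}\,\log^2n$.
\end{lemma}

\begin{proof}
Apply a Haar distributed unitary map of $V'$ to a fixed orthogonal family
of subspaces with these dimensions. Then
\[ \E\,\mu(U_i)=\frac{\E|\Gamma_{U_i}|}{\E|\Gamma_{V'}|}\,\mu(V')
\le A\sqrt{k_i}\,\log n. \]
Now use Markov's inequality for $\sum_i\mu(U_i)/\sqrt{k_i}$.
\end{proof}

The last estimate of this section is a Lipschitz code with the following
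property: a coordinatewise upper bound for a codeword confines the encoded
point to a short list. Put $\eta=1/(A_1\log n)$, where $A_1$ is a large
universal constant.

\begin{proposition}\label{prop-code}
Let $2\le L\le n$ be an integer and let $M\ge1$. Let $\mathcal T$ be a
subset of a Euclidean space $U$, all of whose $\eta$-separated subsets
have at most $e^M$ points. Then there are $d\le AML$ and a map
$\psi:U\to\R^d$, with $|\psi|\le2$ and with Lipschitz constant at most
$1/(20\eta)$, such that the following holds. For every $u\in\R_+^d$ with
$\sum u_a\le L/20$, the set
\[ \mathcal T(u)=\bigl\{t\in\mathcal T:\ |y-\psi(t)|\le\tfrac15
\ \ for\ some\ y\in\R^d\ with\ y_a^2\le u_a\ for\ all\ a\bigr\} \]
is covered by at most $L$ balls of radius $1/4$ centered in $\mathcal T$.
\end{proposition}

\begin{proof}
Let $\mathcal N$ be a maximal $\eta$-separated subset of $\mathcal T$, and
put $p=1/(10L)$. With $\zeta$ uniform in $[0,1]$, the random function
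$t\mapsto\lfloor\langle\Gamma_U,t\rangle+\zeta\rfloor$ separates $t$ from
$t'$ with probability $\E\min(1,|\langle\Gamma_U,t-t'\rangle|)$. This is
at most $|t-t'|$, and it is at least $1/32$ when $|t-t'|\ge1/8$.

Partition $\mathcal N$ according to the values of $q=\lceil64\log n\rceil$
independent copies of this function. Two points at distance at least $1/8$
share a cell with probability at most $n^{-2}\le p$. Mark each cell
independently with probability $p$, and let $\mathcal R$ be the union of
the marked cells. Then $\PP(t\in\mathcal R)=p$, and
\[ \PP(\mbox{exactly one of }t,t'\mbox{ is in }\mathcal R)\le2pq|t-t'|, \]
\[ \PP(t,t'\in\mathcal R)\le2p^2\quad\mbox{if }|t-t'|\ge1/8. \]
In particular, $\mathcal R$ meets a given $\frac18$-separated set of $L$
points with probability at least $Lp-L^2p^2=0.09$. We choose $A_1$ so
that $160q\eta\le1/800$.

Take independent copies $\mathcal R_1,\ldots,\mathcal R_d$ and put
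$S(t)=\{a:t\in\mathcal R_a\}$. We require the following for points of
$\mathcal N$:
\begin{enumerate}
\item[(a)] $|S(t)|\le4pd$,
\item[(b)] $|S(t)\triangle S(t')|\le pd/400$ whenever $|t-t'|\le80\eta$,
\item[(c)] $|S(t_1)\cup\ldots\cup S(t_L)|\ge0.08\,d$ whenever
$t_1,\ldots,t_L$ are $\frac18$-separated.
\end{enumerate}
By Chernoff's inequality, each of the at most $2e^{2M}$ conditions in (a)
and (b) fails with probability at most $e^{-pd/A}$. Each of the at most
$e^{ML}$ conditions in (c) fails with probability at most $e^{-d/A}$. So
all of them can be satisfied when $d$ is a large constant multiple of $ML$.

On $\mathcal N$ define $\psi(t)={\bf 1}_{S(t)}/\sqrt{pd}$. By (a) we have
$|\psi|\le2$. The Lipschitz bound on $\mathcal N$ follows from (b) if
$\eta\le|t-t'|\le80\eta$, and from $|\psi|\le2$ otherwise. Extend $\psi$
to $U$ by Kirszbraun's theorem, and compose with the nearest point map
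onto the ball of radius $2$.

Given $u$, let $Q=\{a:u_a\ge1/(4pd)\}$, so that $|Q|\le d/50$. Let
$t\in\mathcal T(u)$, with a corresponding vector $y$, and let
$t'\in\mathcal N$ be within $\eta$ of $t$. Then $|y-\psi(t')|\le1/4$. Each
index in $S(t')\setminus Q$ contributes at least $1/(4pd)$ to
$|y-\psi(t')|^2$, whence $|S(t')\setminus Q|\le d/(40L)$. For any $L$ such
points $t'$, the union of the sets $S(t')$ therefore has at most
$d/50+d/40$ elements. By (c), these points are not $\frac18$-separated. A
maximal $\frac18$-separated set of such points gives the required
centers, since $\frac18+\eta\le\frac14$.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}\label{sec-proof}

We need two more statements. The first lets us make a copy of a vector of
actions, which can still be read with high precision after a perturbation.

\begin{lemma}\label{lem-copy}
There is a universal constant $\Lambda_0$ with the following property. Let
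$D\ge2$ and $1/\delta\ge D$ be integers, and let $Y$ be a Euclidean space
of real dimension $d\ge40D$. Let $\mathcal F$ be a non-empty family of at
most $\delta^{-D}$ linear subspaces of $Y$, of dimension at most $d/2$
each. Suppose that $\Lambda\ge\Lambda_0$ and
$d\log\Lambda\ge100D\log(1/\delta)$. Then there is a smooth map
$\gamma:\R^D\to\Lambda B_Y$ such that for all $I,I'\in[0,1]^D$ and
$F\in\mathcal F$,
\[ \dist\bigl(\gamma(I)-\gamma(I'),F\bigr)<1\quad\Longrightarrow\quad
\|I-I'\|_\infty\le2\delta. \]
\end{lemma}

The second is the main step of the construction. From now on
\[ r=\log^{-6}n,\qquad\rho=(10\Lambda_0+3)\,r. \]

\begin{proposition}\label{prop-local}
Let $n$ be large and assume~(\ref{eq-width}). Let $U$ and $W=\CC^D$ be
orthogonal complex subspaces of $\CC^n$, with unitary coordinates on $W$,
and suppose that $D\ge A_2\,\mu(U)^2\log^{-7}n$. Then there are a
symplectic embedding $\Phi$ of a neighborhood of $\rho B_U\times rB_W$ into
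$U\oplus W$, and a continuous map
\[ m:[0,1]^D\to(4\log n)K \]
which is affine on every simplex of $\Sigma(D,n^{-2})$, with the following
property. If $(x,w)\in\rho B_U\times rB_W$ and $(x',w')=\Phi(x,w)$, then
\[ |x'-x|\le r,\qquad|w'|\le2r,\qquad x'+m(I(w'))\in(4\log n)K. \]
\end{proposition}

The vector $m(I)$ will in general have a component in $W$, so
Lemma~\ref{lem-control} alone does not allow us to add it. This is where
Lemma~\ref{lem-copy} enters. We prove both statements at the end of the
section, after deducing the theorem from them.

\begin{proof}[{\bf Proof of Theorem~\ref{thm-main}}]
{\it Step 1: Normalization.} After a dilation we may assume that
$c_B^{lin}(K-K)=3\pi$. By symmetry, $K-K$ contains a linear symplectic
image $\mathcal E_0$ of $\sqrt2B$. Let $\mathcal E_1$ be John's ellipsoid
of $K-K$, and define an ellipsoid $E$ by
$h_E^2=(h_{\mathcal E_0}^2+h_{\mathcal E_1}^2)/2$. It lies in $K-K$, and
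it contains $\mathcal E_0/\sqrt2$ and $\mathcal E_1/\sqrt2$. After a linear
symplectic map, $E=E(a_1,\ldots,a_n)$ with $a_1\ge1$. Put the centroid of
$K$ at the origin, so that $-K\subset2nK$. Then
\begin{equation}\label{eq-normal}
B\subset E\subset K-K\subset(2n+1)K,\qquad K\subset2\sqrt n\,E.
\end{equation}
We will show that for large $n$ the ball $rB$ embeds symplectically into
$(6\log^2n)K$. This gives $c_B(K)\ge\pi/(36\log^{16}n)$. For bounded $n$
the theorem follows directly from~(\ref{eq-normal}).

\medskip
{\it Step 2: Splitting the coordinates.} We choose an orthogonal
decomposition into complex subspaces
\[ \CC^n=U_0\oplus U_1\oplus\ldots\oplus U_T,\qquad
U_i=W_i\oplus Y_i\quad(i\ge1), \]
a complex subspace $V'$ containing all the $W_i$, and two numbers $b$ and
$\Lambda$. Write $D_i=\dim_\CC W_i$. Since the diameter of $K$ is not
bounded in terms of $n$, we distinguish two cases.

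{\it Case I: $a_{\lfloor n/2\rfloor}\le n^{10}$.} Let $V'$ be spanned by
the first $\lfloor n/2\rfloor$ complex coordinates, and put $b=n^{10}$ and
$\Lambda=\Lambda_0$. Let $k_i=\lfloor4^{-i}n\rfloor$, and let $T$ be the
first index with $k_T\le\log^7n$. Take $U_1,\ldots,U_T\subset V'$ from
Lemma~\ref{lem-blocks}, and split them so that
$D_i=\lfloor k_i/\log^2n\rfloor$. Let $U_0$ be their orthogonal complement
in $\CC^n$.

{\it Case II: $a_{\lfloor n/2\rfloor}>n^{10}$.} Put $T=1$. Let $U_0$ be
spanned by the first $\lfloor n/2\rfloor$ coordinates, $W_1$ by the next
$D_1=\lfloor n/\log^2n\rfloor$, and $Y_1$ by the remaining ones. Put
$V'=U_0\oplus W_1$, let $b$ be the largest semi-axis of $E\cap V'$, and put
$\Lambda=\sqrt b$.

In both cases $T\le\log n$ and $b\ge n^{10}$. Write $P=P_{V'}$,
$P^\perp={\rm Id}-P$ and $\eps=b^{-9}$. By~(\ref{eq-normal}) we have
$|Px|\le2\sqrt n\,b$ on $K$. By Proposition~\ref{prop-core} and
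Lemma~\ref{lem-blocks}, $\mu(U_{i-1})^2\le AD_i\log^6n$. So
Proposition~\ref{prop-local} applies to each pair $(U_{i-1},W_i)$, and gives
maps $\Phi_i$ and $m_i$. We extend $\Phi_i$ by the identity in the other
coordinates. Since $|Pm_i|\le nb$ and $m_i$ is affine on the simplices of
$\Sigma(D_i,n^{-2})$,
\begin{equation}\label{eq-lip}
|Pm_i(I)-Pm_i(I')|\le2n^4b\,\|I-I'\|_\infty\le b^2\|I-I'\|_\infty.
\end{equation}

The image of $m_j$ lies in a union of at most $n^{3D_j}$ real linear
subspaces of dimension at most $D_j+1$, and $\sum_{j\ge i}D_j\le2D_i$.
Hence there is a family $\mathcal F_i$ of at most $2n^{12D_i}$ subspaces of
$Y_i$, of real dimension at most $8D_i$, whose union contains all the vectors
\begin{equation}\label{eq-family}
P_{Y_i}(P^\perp+\tau P)\sum_{j\ge i}\bigl(m_j(I_j)-m_j(I_j')\bigr),
\qquad\tau\in\{0,1\},\quad I_j,I_j'\in[0,1]^{D_j}.
\end{equation}
Put $\delta=1/\lceil b^{12}\rceil$. In both cases
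$\dim_\R Y_i\ge\frac12D_i\log^2n$ and
$\log(1/\delta)\le A\log n\,\log\Lambda$. Thus Lemma~\ref{lem-copy} applies
to $Y_i$ and $\mathcal F_i$, and gives a map
$\gamma_i:\R^{D_i}\to\Lambda B_{Y_i}$.

\medskip
{\it Step 3: The first embedding.} Let $\widetilde m_i$ be a smooth map from
$\R^{D_i}$ to $(V')^\perp$ which is within $\eps$ of $P^\perp m_i$ on the
unit cube. Let $\Theta_i$ be the symplectomorphism of
Lemma~\ref{lem-control} for $W=W_i$ and
$\xi=10r\gamma_i+\widetilde m_i$. Consider
\[ \Psi=\Theta_T\circ\Phi_T\circ\ldots\circ\Theta_1\circ\Phi_1. \]
This is a symplectic embedding of a neighborhood of $rB$. Indeed, follow a
point of $rB$. When $\Phi_i$ is applied, its $W_i$-component has not yet
been changed. Its $U_{i-1}$-component has norm at most $r$ if $i=1$. If
$i\ge2$ we are in Case I, where $(V')^\perp\subset U_0$, and this component
has norm at most $2r+r+10\Lambda_0r=\rho$.

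Let $\Omega=\Psi(rB)$, and follow the point which ends at $z\in\Omega$.
Immediately after $\Phi_i$ is applied, denote its $U_{i-1}$-component by
$x_{i-1}$, and the actions of its $W_i$-component by $I_i=I_i(z)$. Then
\[ z=x_0+\ldots+x_{T-1}+x_T+\sum_{i=1}^T\widetilde m_i(I_i), \]
where $x_T\in U_T$ and $|P_{W_T}x_T|\le2r$. The $Y_i$-component starts in
$rB$, and $\Phi_{i+1}$ changes it by at most $r$. Therefore
\begin{equation}\label{eq-copy}
|P_{Y_i}x_i-10r\gamma_i(I_i)|\le2r,\qquad 1\le i\le T.
\end{equation}

We know that $x_{i-1}+m_i(I_i)\in(4\log n)K$, and it remains to place $x_T$.
In Case I we have $|x_T|\le\rho$ and $\rho\,\mu(U_T)\le A\log^{-1/2}n$. So
$x_T\in C$ by~(\ref{eq-inradius}), and we put $m_*=m_C$. In Case II the
semi-axes of $E$ are at least $n^{10}$ in $W_1$ and at least $b$ in $Y_1$.
So $x_T\in n^{-4}E\subset K$, and we put $m_*=0$. Define
\[ f_0:\Omega\to V',\qquad f_0(z)=\sum_{i=1}^TPm_i(I_i(z)). \]
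Adding the above inclusions, and absorbing the error $T\eps B$
by~(\ref{eq-normal}), we obtain
\begin{equation}\label{eq-inside}
z+f_0(z)+m_*\in(5\log^2n)K,\qquad z\in\Omega.
\end{equation}
Note also that $|f_0|\le b^2$ and $|Pz|\le(T+1)(\rho+r)\le1$ on $\Omega$.

\medskip
{\it Step 4: The map $f_0$ is almost locally constant.} We claim that for
$z,z'\in\Omega$ and $\tau\in\{0,1\}$,
\begin{equation}\label{eq-slow}
|z+\tau f_0(z)-z'-\tau f_0(z')|\le r\quad\Longrightarrow\quad
|f_0(z)-f_0(z')|\le\eps.
\end{equation}
Write $I_i'=I_i(z')$. By~(\ref{eq-lip}), and since $2T\delta b^2\le\eps$,
it is enough to show that $\|I_i-I_i'\|_\infty\le2\delta$ for all $i$. We
use induction on $i$. Projecting the hypothesis to $Y_i$ and
using~(\ref{eq-copy}), we get
\[ \Bigl|10r\bigl(\gamma_i(I_i)-\gamma_i(I_i')\bigr)
+P_{Y_i}(P^\perp+\tau P)\sum_{j=1}^T\bigl(m_j(I_j)-m_j(I_j')\bigr)\Bigr|
\le5r+2T\eps. \]
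Terms with $j<i$ occur only in Case I, where $P_{Y_i}P^\perp=0$. By the
induction hypothesis and~(\ref{eq-lip}) they contribute at most $\eps$. The
remaining terms form a vector of the type~(\ref{eq-family}). Hence
$\gamma_i(I_i)-\gamma_i(I_i')$ is at distance less than $1$ from a member of
$\mathcal F_i$, and Lemma~\ref{lem-copy} completes the induction.

\medskip
{\it Step 5: The last translation.} Extend $f_0$ to $\CC^n$ by composing it
with a measurable nearest point map onto $\Omega$. Let $f$ be the convolution
of this extension with a smooth probability density $\varphi$, supported in
$\frac r8B$, with $\int|\nabla\varphi|\le An/r$. If $z\in\Omega$, then
by~(\ref{eq-slow}) with $\tau=0$ the extension is within $\eps$ of $f_0(z)$
on $z+\frac r4B$. It follows that
\begin{equation}\label{eq-f}
|f(x)-f_0(z)|\le\eps,\quad\|df(x)\|\le An\eps/r\le b^{-8}
\qquad\mbox{for }|x-z|\le r/8.
\end{equation}

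Let $\mathcal O$ be the open $\frac r{16}$-neighborhood of $\Omega$, and let
$\Xi(x)=x+f(x)$. The map $\Xi$ is injective on $\mathcal O$. Indeed, suppose
that $\Xi(x)=\Xi(x')$, and choose $z,z'\in\Omega$ within $r/16$ of $x,x'$.
Then the hypothesis of~(\ref{eq-slow}) holds with $\tau=1$, so
$|x-x'|=|f(x)-f(x')|\le3\eps$. The segment $[x,x']$ thus lies in
$z+\frac r8B$, where $f$ is a strict contraction, and so $x=x'$.

Finally we correct $\Xi$ by Moser's method. Since $f$ takes values in the
complex subspace $V'$,
\[ \Xi^*\omega=\omega+d\alpha,\qquad
\alpha=\omega\bigl(Px+\tfrac12f(x),\,df\bigr). \]
By~(\ref{eq-f}), on $\mathcal O$ we have $|\alpha|\le b^{-5}$ and
$\|\Xi^*\omega-\omega\|\le3b^{-8}$. So the forms $\omega_t=\omega+t\,d\alpha$,
$0\le t\le1$, are symplectic, and the vector field defined by
$\iota_{X_t}\omega_t=-\alpha$ has norm at most $2b^{-5}$. Its time-one map
$\sigma$ is defined on the $\frac r{32}$-neighborhood of $\Omega$, takes values
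in $\mathcal O$, and satisfies $\sigma^*\Xi^*\omega=\omega$. For $z\in\Omega$,
the point $\Xi(\sigma(z))$ is within $3b^{-5}$ of $z+f_0(z)$.
By~(\ref{eq-inside}) and~(\ref{eq-normal}), the map
$m_*+\Xi\circ\sigma\circ\Psi$ embeds $rB$ symplectically into $(6\log^2n)K$.
\end{proof}

It remains to prove Proposition~\ref{prop-local} and Lemma~\ref{lem-copy}.

\begin{proof}[{\bf Proof of Proposition~\ref{prop-local}}]
Let $\Pi=\{(u,\theta):u>0,\ 0<\theta<1\}$, with the form $du\wedge d\theta$.
We use two planar symplectic embeddings. The first is the polar coordinates
map $(u,\theta)\mapsto\sqrt{u/\pi}\,e^{2\pi i\theta}$ from $\Pi$ to $\CC$,
under which $u$ becomes the action. The second is a symplectic embedding
$\chi$ of the open unit disc into $\Pi$ such that
\begin{equation}\label{eq-strip}
u(\chi(\zeta))\le\pi|\zeta|^2+\frac{r^2}{2n}.
\end{equation}
Such an embedding exists with any positive error term. It sends concentric
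circles to nested, almost rectangular loops (see Section~3.1 of~\cite{Sch}).

Write $\mu=\mu(U)$, $C_U=C\cap U$ and $s_j=2^{-j}\rho$. Let $j_0$ be the
first index $j\ge0$ with $s_j\mu<1$. Since $\mu\le A\sqrt n\log n$, we have
$j_0\le\log n$. For $j<j_0$ put
\[ \mathcal T_j=\{t\in B_U:h_{C_U}(t)\le s_j\},\qquad
\beta_j=10\eta^2s_j^2,\qquad L_j=\lceil100r^2/\beta_j\rceil. \]
For large $n$ we have $4\sum_j\beta_j\le r^2/4$ and
\begin{equation}\label{eq-L}
2\le L_j\le\frac{11r^2}{\eta^2s_j^2}\le\min\bigl(n,\,s_j^{-2}\bigr).
\end{equation}
Moreover $\E\sup_{t\in\mathcal T_j}\langle\Gamma_U,t\rangle\le s_j\mu$. By
Sudakov's inequality (see~\cite{Pi1}), an $\eta$-separated subset of
$\mathcal T_j$ has at most $\exp(As_j^2\mu^2/\eta^2)$ points.
Proposition~\ref{prop-code} therefore gives a code $\psi_j:U\to\R^{d_j}$ for
$\mathcal T_j$ and $L_j$, with
\[ d_j\le A\,\frac{s_j^2\mu^2}{\eta^2}\cdot\frac{r^2}{\eta^2s_j^2}
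\le A\mu^2\log^{-8}n. \]
The scale $s_j$ has cancelled. If $A_2$ is large then $\sum_jd_j\le D$, and
we reserve disjoint groups of $d_j$ coordinates of $W$. Denote the actions of
the $j$-th group by $I^{(j)}$.

The map $\Phi$ is a composition of $j_0$ steps, numbered from $0$. Step $j$
moves $x\in U$ and the $j$-th group. It preserves the actions of the earlier
groups, and does not involve the other coordinates. We construct the steps so
that, before step $j$,
\begin{equation}\label{eq-induction}
x\in G_j+s_jB_U,\qquad G_j=jC_U+\sum_{i<j}Z_i(I^{(i)}).
\end{equation}
Here each $Z_i(\cdot)$ is a continuous family of compact convex subsets of $U$,
indexed by $[0,1]^{d_i}$. We also keep $|x|\le\rho+r$. For $j=0$ both
conditions hold by assumption. We now describe step $j$, omitting the index
from $s,\beta,L,d,\psi$ and $\mathcal T$.

\medskip
{\it The Hamiltonian.} Let $I^-=(I^{(i)})_{i<j}$, and let $t(x,I^-)$ be the
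difference between $x$ and its nearest point in $G_j+C_U$. This map is
continuous, and is $1$-Lipschitz in $x$. If~(\ref{eq-induction}) holds, then
$t=t(x,I^-)$ satisfies $|t|\le s$ and
\[ h_{G_j}(t)+h_{C_U}(t)=\langle t,x-t\rangle\le\langle t,x\rangle
\le h_{G_j}(t)+s^2. \]
Hence $t/s\in\mathcal T$. By convolution, choose a smooth map $\phi(x,I^-)$
with values in $\R^d$ and $|\phi|\le2$, whose Lipschitz constant in $x$ is at
most $1/(20\eta s)$, and such that
\[ \bigl|\phi(x,I^-)-\psi\bigl(t(x,I^-)/s\bigr)\bigr|\le1/10 \]
for $|x|\le1$ and $I^-$ in the unit cube.

Apply $\chi$ to each coordinate of the $j$-th group, obtaining
$(u_a,\theta_a)\in\Pi$ for $1\le a\le d$. Then apply the time-one map of
\[ H=\pm\beta\sum_{a=1}^d\theta_a\,\phi_a(x,I^-)^2, \]
with the sign for which $\dot u_a=\beta\phi_a^2$. The flow preserves the
$\theta_a$ and $I^-$, and does not decrease the $u_a$. Moreover
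\[ \sum_a\dot u_a\le4\beta,\qquad
|\dot x|\le2\beta\,|\phi|\,\|d_x\phi\|\le2\eta s. \]
So the flow exists for all positive times and stays in $\Pi^d$. We end the
step by returning to $\CC^d$ through polar coordinates, so that
$I^{(j)}_a=u_a(1)$. The whole step is a symplectic embedding.

Over all the steps, $x$ moves by at most $4\eta\rho\le r$.
By~(\ref{eq-strip}), the sum of all the actions in $W$ never exceeds
$\pi r^2+r^2/2+r^2/4\le4r^2$. This gives the first two assertions of the
proposition.

\medskip
{\it Reading the actions.} Let $t$ be the value of $t(x,I^-)$ at the start of
the step, and let $y$ be the time average of $\phi$ along the trajectory.
During the flow $\phi$ changes by at most $1/10$. Hence
\begin{equation}\label{eq-record}
|y-\psi(t/s)|\le\frac15,\qquad
I^{(j)}_a\ge\beta\int_0^1\phi_a^2\ge\beta y_a^2.
\end{equation}
For a vertex $v$ of $\Sigma(d,n^{-2})$ put $u^v_a=(v_a+n^{-2})/\beta$. If
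$\sum_au_a^v\le L/20$, take the centers of the covering of $\mathcal T(u^v)$
from Proposition~\ref{prop-code} and multiply them by $s$. Let $Z^v$ be the
convex hull of these points and the origin. For the other vertices put
$Z^v=\{0\}$. Since $Ls^2\le1$ by~(\ref{eq-L}), Lemma~\ref{lem-list} gives
points $m^v$ with $m^v+Z^v\subset2K$. Define
\[ Z_j(I)=\sum_v\lambda_v(I)Z^v,\qquad m^{(j)}(I)=\sum_v\lambda_v(I)m^v. \]
Then $0\in Z_j(I)$ and $m^{(j)}(I)+Z_j(I)\subset2K$ for all $I\in[0,1]^d$.

Suppose that $\lambda_v(I^{(j)})>0$. Then $u_a^v\ge I_a^{(j)}/\beta$ for all
$a$, and
\[ \sum_au_a^v\le\frac{4r^2+2/n}{\beta}\le\frac{5r^2}{\beta}\le\frac L{20}. \]
By~(\ref{eq-record}) we have $t/s\in\mathcal T(u^v)$, and so
$t\in Z^v+\frac s4B_U$. Averaging over $v$ gives
$t\in Z_j(I^{(j)})+\frac s4B_U$. After the step, therefore,
\[ x\in G_j+C_U+Z_j(I^{(j)})+\Bigl(\frac s4+2\eta s\Bigr)B_U
\subset G_{j+1}+s_{j+1}B_U. \]
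This is~(\ref{eq-induction}) for $j+1$.

At the end $s_{j_0}B_U\subset2C$, by~(\ref{eq-inradius}). Put
\[ m(I)=(j_0+2)\,m_C+\sum_{j<j_0}m^{(j)}(I^{(j)}). \]
This map is affine on the simplices of $\Sigma(D,n^{-2})$. Its values, and
the points $x'+m(I(w'))$, lie in $(3j_0+2)K\subset(4\log n)K$.
\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-copy}}]
Attach to each vertex $v$ of $\Sigma(D,\delta)$ an independent copy $g_v$ of
$\sqrt{\Lambda/d}\;\Gamma_Y$. Fix $F\in\mathcal F$ and two simplices. Let $S$
be the set of their vertices, so that $|S|\le2D+2\le d/10$. Define
$G:\R^S\to Y$ by $G\xi=\sum_{v\in S}\xi_vg_v$. By the standard bound for the
norm of a Gaussian matrix, $\PP(\|G\|>\Lambda)\le e^{-\Lambda d/8}$ when
$\Lambda\ge16$. Since $\dim F^\perp\ge d/2$, a fixed unit vector $\xi$ satisfies
\[ \PP\bigl(\dist(G\xi,F)\le2\bigr)\le(A/\sqrt\Lambda)^{d/2}. \]
The unit sphere of $\R^S$ has a $\Lambda^{-1}$-net with at most
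$(3\Lambda)^{d/10}$ points. Hence, if $\Lambda_0$ is large, then outside an
event of probability at most $\Lambda^{-d/10}\le\delta^{10D}$ we have
\[ |\xi|\le\dist(G\xi,F)\le|G\xi|\le\Lambda|\xi|\qquad
\mbox{for all }\xi\in\R^S. \]
There are at most $\delta^{-5D}$ choices of $F$ and of the two simplices. So
we can fix the $g_v$ such that these inequalities hold for all choices.

Put $\gamma(I)=\sum_v\sqrt{\lambda_v(I)}\,g_v$. Then $|\gamma|\le\Lambda$. If
$\|I-I'\|_\infty>2\delta$, the coefficient vectors of $\gamma(I)$ and
$\gamma(I')$ are unit vectors with disjoint supports. Thus
$\dist(\gamma(I)-\gamma(I'),F)\ge\sqrt2$ for every $F\in\mathcal F$. Finally,
extend $\gamma$ to $\R^D$ through the nearest point map onto the cube, and
convolve it with a smooth probability density of sufficiently small support.
\end{proof}

\section{Better bounds for special classes of bodies}\label{sec-special}

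The factor $\sqrt n$ in Theorem~\ref{thm-ratio} came only from the estimate
$\gamma_X\le\sqrt{2n}\,\|J\|_X$. For many bodies a dimension-free estimate is
available. Recall that the cotype-$2$ constant $C_2(\mathcal X)$ of a normed
space $\mathcal X$ is the least $\kappa$ such that
\[ \sum_i\|x_i\|^2\le\kappa^2\,\E\Bigl\|\sum_i\epsilon_ix_i\Bigr\|^2 \]
for all finite families of vectors, where the $\epsilon_i$ are independent
random signs. Pisier's factorization theorem (Theorem~4.1 in~\cite{Pi2}) states
that an operator $S:\mathcal X\to\mathcal Y$ between finite dimensional spaces
has Hilbertian factorization norm at most
$(2C_2(\mathcal X^*)C_2(\mathcal Y))^{3/2}\|S\|$.

\begin{theorem}\label{thm-cotype}
Let $K\subset\R^{2n}$ be a convex body, and let $\kappa$ be the cotype-$2$
constant of the space with unit ball $K-K$. Then
\[ c^Z(K)\le A\kappa^3\log^{16}(2n)\,c_B(K). \]
\end{theorem}

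\begin{proof}
Let $X=K-K$. For the operator $J$ of Lemma~\ref{lem-linear}, the target and the
dual of the domain both have unit ball $X$. Hence
$\gamma_X\le(2\kappa^2)^{3/2}\|J\|_X$. Now apply Lemma~\ref{lem-linear} and
Theorem~\ref{thm-main}.
\end{proof}

The constant $\kappa$ is an affine invariant of $K$. So in each of the following
examples the body may be in an arbitrary position with respect to $\omega$.

The difference body of the standard simplex is
$\{x\in\R^{2n+1}:\sum x_i=0,\ \sum|x_i|\le2\}$. It is the unit ball of a subspace
of $\ell_1$, and so $\kappa\le\sqrt2$. If $K$ is the positive part of the unit
ball $B_p$ of $\ell_p^{2n}$, where $1\le p\le2$, then
$B_p\subset K-K\subset2B_p$, and $\kappa$ is again bounded. Next, let $K$ be the
set of positive semi-definite Hermitian $k\times k$ matrices of trace one, with
$k\ge3$ odd, so that its dimension $k^2-1$ is even. Then $K-K$ consists of the
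traceless Hermitian matrices of trace norm at most $2$, and $\kappa$ is bounded
by a theorem of Tomczak-Jaegermann~\cite{TJ}. Finally, the constant of a product
of two bodies is at most $\sqrt2$ times the larger of their constants. We
conclude:

\begin{corollary}
Any two normalized symplectic capacities agree up to a factor $A\log^{16}(2n)$
on all simplices in $\R^{2n}$ and on all Lagrangian products of two simplices.
The same holds on all invertible affine images of the positive part of $B_p$,
$1\le p\le2$, and of the above sets of matrices.
\end{corollary}

\begin{remark}
{\rm Gluskin and Ostrover~\cite{GO} found a rotated cube $Q\subset\R^{2n}$ with
$c_B^{lin}(Q)\le\pi$ and $c_B(Q)\ge\sqrt{n/2}$. So the power of $n$ in
Theorem~\ref{thm-ratio} cannot be lowered by means of Theorem~\ref{thm-main}
alone. To answer Question~\ref{question} for all bodies along these lines, even
up to logarithms, one would have to start from a non-linear symplectic ball in
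$K-K$.}
\end{remark}

\end{document}
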